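# Making sense of Tensor Field Theory: construction of the $T^4_5$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, at small coupling, the just renormalizable tensor field theory of rank five with quartic melonic interactions on $U(1)^5$. All its correlation functions, non-melonic contributions included, converge when the ultraviolet cutoff is removed. The limits are holomorphic in the renormalized coupling on a cardioid-like domain of opening $2\pi$, and are the Borel sums of the renormalized perturbation series. At positive coupling they are the moments of a non-Gaussian probability measure, although the bare coupling tends to zero. The model is therefore asymptotically free in the non-perturbative sense.

## Introduction

Few just renormalizable field theories are known to exist beyond perturbation theory. The classical example, the two-dimensional Gross–Neveu model [GK85, FMRS86], is Fermionic, while the Bosonic $\phi^4_4$ model has Gaussian scaling limits [AD21]. Tensor field theories [BR13] provide other Bosonic candidates, since their non-local interactions make them perturbatively asymptotically free [Riv15]. The super-renormalizable models $T^4_3$ and $T^4_4$ were built by loop vertex expansions [DR16, RV19], and later by stochastic analysis [CF23].

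The next model, $T^4_5$, is just renormalizable [ART15]. Its melonic closed equations were studied perturbatively and numerically in [OPVW15]. For a related gauge invariant model of rank six, the melonic equations were solved at small coupling in [LOR15]. The work closest to ours is that of Rivasseau and Vignes-Tourneret [RV21]. They classified the divergent graphs of $T^4_5$ and proved a flow equation $g_{j+1}-g_j=\beta_jg_j^2+O(g_j^3)$ for the melonic coupling, on a domain which shrinks to a point as the cutoff is removed. Assuming that the flow is holomorphic uniformly in the cutoff, and autonomous, they found cardioid-like domains on which it stays bounded. They also stated what a solution of the model should provide: correlation functions holomorphic in such a domain, with the perturbative Taylor series, and Borel summable.

We solve the model in this sense, with no assumption on the flow, and we also construct its measure (Theorem 1.1). To our knowledge, no cutoff-independent bound on the full non-perturbative correlation functions was previously known.

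The proof uses no expansion in graphs. We translate the intermediate matrix fields to their melonic saddle point, as was done for invariant tensor models in [NDE15, DG15]. The Laplacian then appears only as an external matrix, as in the models of Kontsevich [Kon92] and Grosse–Wulkenhaar [GW14]. A formula of Eynard and Prats Ferrer [EP06] reduces every correlation function to an integral over eigenvalues. We integrate each eigenvalue along a contour which turns with the phase of the running coupling. Asymptotic freedom is what makes the resulting integrals bounded: the Hilbert–Schmidt norm of the quadratic interaction between colours is controlled by the convergent series $\sum_j|g_j|^2$.

Section 1 defines the model and states the result. Section 2 solves the melonic sector, and Section 3 performs the reduction to eigenvalues. Section 4 contains the uniform bounds. In Section 5 we remove the cutoff and prove Borel summability. Section 6 constructs the measure.

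We work at small coupling and with the colour-factorized cutoff of [DR16, ART15, CF23], rather than the rotation invariant cutoff of [RV21]. We do not address the independence of the limit from this choice.

## 1. The model

### 1.1. The bare measure

Let $N\ge1$ and $I=\{-N,\dots,N\}$. Bold letters denote tuples. Unless stated otherwise, $\mathbf n$ runs over $I^5$, $\mathbf p$ over $I^4$, and the colour $c$ over $\{1,\dots,5\}$. We write $\langle x\rangle=\max(1,|x|)$. For a family $y_{c,n}$, possibly independent of $c$, we put $y(\mathbf n)=\sum_cy_{c,n_c}$.

A tensor $T\in(\mathbb C^I)^{\otimes5}$, extended by zero, gives the Fourier coefficients of a field on $U(1)^5$. Let $M_c(T)$ be the partial trace of $|T\rangle\langle T|$ over all colours but $c$. The bare measure is
$$
d\nu_N(T)\propto\exp\Big(-Z_b\sum_{\mathbf n}(\mathbf n^2+m_b^2)|T_{\mathbf n}|^2-\frac{g_bZ_b^2}{2}\sum_c\operatorname{Tr}M_c(T)^2\Big)\,dT .
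$$
It is a probability measure if $g_b,Z_b>0$ and $m_b^2$ is real, of either sign. Its correlation functions are the moments
$$
S_N=\int T_{\mathbf n^1}\cdots T_{\mathbf n^q}\,\bar T_{\mathbf k^1}\cdots\bar T_{\mathbf k^q}\,d\nu_N .\tag{1.1}
$$
All other moments vanish by phase invariance.

### 1.2. Renormalization conditions

The melonic two- and four-point vertex functions obey the closed equations [RV21, §3.2]
$$
\Gamma_2(\mathbf n)=Z_b(\mathbf n^2+m_b^2)+\sum_{c,\mathbf p}\frac{g_bZ_b^2}{\Gamma_2(n_c,\mathbf p)},\qquad
-\frac1{\Gamma_4(n,k)}=\frac1{g_bZ_b^2}+\sum_{\mathbf p}\frac1{\Gamma_2(n,\mathbf p)\Gamma_2(k,\mathbf p)} .
$$
We use the scheme of [RV21, §4.1], with renormalized mass $m>0$ and renormalized coupling $g$:
$$
\Gamma_2(0)=m^2,\qquad \partial\Gamma_2/\partial n_c^2\,(0)=1,\qquad\Gamma_4(0,0)=-g .
$$
Differentiating the first closed equation shows that, given the third condition, the second one reads $g_bZ_b=g$. We impose it in this form.

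Put $\epsilon=g_b$, $\mu=m_b^2/5$ and $\Gamma_2(\mathbf n)=g\,e(\mathbf n)$, with $e_n=e_{-n}$. Define
$$
G(\mathbf n)=\frac1{e(\mathbf n)},\qquad Q_{nk}=\epsilon+\sum_{\mathbf p}G(n,\mathbf p)G(k,\mathbf p).
$$
Then $\Gamma_4(n,k)=-g^2/Q_{nk}$, and the equations become
$$
\epsilon e_n=n^2+\mu+\sum_{\mathbf p}G(n,\mathbf p),\qquad e_0=\frac{m^2}{5g},\qquad Q_{00}=g.\tag{1.2}
$$
Subtracting two instances of the first equation gives the Ward identity
$$
(e_n-e_k)\,Q_{nk}=n^2-k^2.\tag{1.3}
$$

### 1.3. The result

Let $\Sigma(\theta,r)=\{g:0<|g|<r,\ |\arg g|<\theta\}$.

**Theorem 1.1.** *Fix $m>0$. For every $\theta\in(\pi/2,\pi)$ there is $r_\theta>0$, independent of $N$ and of the correlation function, such that the following holds on $\Sigma(\theta,r_\theta)$.*

1. *(Asymptotic freedom.) The equations (1.2) have a solution holomorphic in $g$. For $g>0$ it is real and $g_b,Z_b>0$. Uniformly in $N$,*
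$$g_b=\frac{g\,(1+O(g))}{1+2\pi^2g\log N},$$
*and $g_b\log N\to1/(2\pi^2)$ as $N\to\infty$.*
2. *(Ultraviolet limit.) Each correlation function $S_N(g)$ extends holomorphically from $g>0$ to the sector. It converges uniformly there to a function $S(g)$ as $N\to\infty$.*
3. *(Borel summability.) The coefficients of the renormalized perturbation series of $S_N$ have limits $a_k$. There is $C$ such that, for all $n\ge0$,*
$$\Big|S(g)-\sum_{k<n}a_kg^k\Big|\le C^{n+1}\,n!\,|g|^n .\tag{1.4}$$
*In particular $S$ is the Borel sum of $\sum_k a_kg^k$.*
4. *(The measure.) For small $g>0$, $\nu_N$ converges weakly on $H^{-s}(U(1)^5)$, $s>3/2$, to a non-Gaussian probability measure $\nu$. Its moments are the functions $S(g)$, they determine it, and*
$$\int|T_{\mathbf n}|^2\,d\nu\sim\frac1{2\pi^2g\,\mathbf n^2\log|\mathbf n|}\qquad(|\mathbf n|\to\infty).\tag{1.5}$$

The union of these sectors is a cardioid-like domain, cut along the negative axis.

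From now on we fix $\theta\in(2\pi/3,\pi)$ and put $\delta=\cos(\theta/2)$. The constants $C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $m$ and $\theta$, and on the indices in (1.1) when a correlation function is involved. We assume $|g|<r_0$, where $r_0=r_0(m,\theta)$ is small enough.

## 2. The melonic sector

For $t\ge0$, let $t^*$ be the point of $[1,N^2]$ closest to $t$, and set
$$
\ell(t)=g^{-1}+\pi^2\log t^*,\qquad\lambda(t)=|g|^{-1}+\pi^2\log t^* .
$$
We work on the domain
$$
\mathcal D_N=\Sigma(\theta,r_0)\cup\{0<|g|<r_0:\ 6\pi^2|g|\log N<1\},
$$
on which $\delta\lambda\le|\ell|\le\lambda$. For $1\le t'\le t$ we have
$$
1\le\frac{\lambda(t)}{\lambda(t')}\le1+\pi^2|g|\log\frac t{t'},\qquad\text{hence}\qquad\sum_{\mathbf p^2\le t}\frac1{\langle\mathbf p\rangle^2\lambda(\mathbf p^2)}\le\frac{Ct}{\lambda(t)}.\tag{2.1}
$$

### 2.1. Holomorphic RG flow

Write $e_n=m^2u_0/5+n^2u_n$, with $u_0=1/g$ and $u_{-n}=u_n$. The equations (1.2) at $n=0$ determine $\epsilon$ and $\mu$. The remaining ones say that $1/u_n=Q_{n0}$. Taking differences, they are equivalent to
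$$
u_n-u_{n-1}=\Phi_n(u):=u_nu_{n-1}(e_n-e_{n-1})\sum_{\mathbf p}G(0,\mathbf p)G(n-1,\mathbf p)G(n,\mathbf p),\qquad1\le n\le N.\tag{2.2}
$$
On constant sequences, $\Phi_n$ takes the value
$$
\kappa_n=\sum_{\mathbf p}\frac{2n-1}{(\mathbf p^2+m^2)(\mathbf p^2+m^2+(n-1)^2)(\mathbf p^2+m^2+n^2)}=\frac{2\pi^2}n+O\Big(\frac1{n^2}+\frac n{N^2}\Big).
$$
The estimate follows by comparison with $\int_{\mathbb R^4}p^{-2}(p^2+n^2)^{-2}\,d^4p=\pi^2/n^2$. Thus $g^{-1}+\sum_{k\le n}\kappa_k=\ell(n^2)+O(1)$.

**Proposition 2.1.** *Equation (2.2) has a solution which is holomorphic on $\mathcal D_N$, real for $g>0$, and satisfies*
$$
u_n-u_{n-1}=\kappa_n+O\Big(\frac1{n\lambda(n^2)}\Big),\qquad u_n=\ell(n^2)+O\big(1+\log(|g|\lambda(n^2))\big).\tag{2.3}
$$
*Moreover $u_n=\ell(n^2)(1+O(g))$, and*
$$
e(\mathbf n)=(m^2+\mathbf n^2)\,\ell(\mathbf n^2)(1+O(g)),\qquad|e_n-e_k|\asymp(n^2-k^2)\lambda(n^2)\quad(|k|<|n|).\tag{2.4}
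$$
*If $g>0$ and $u'$ is the solution with cutoff $N'\ge N$, then $|u_n-u'_n|\le Cn/N$ for $0\le n\le N$.*

*Proof.* Put $u_n=g^{-1}+\sum_{k=1}^n(\kappa_k+b_k/k)$ with $\|b\|_\infty<\delta$. Then $|u_n|\ge\delta\lambda(n^2)/2$ and $|u_n-u_{n-1}|\le C/n$. Since $x^2\log x$ is bounded on $(0,1]$, and $k^2\log(n/k)\le n^2-k^2$, we get
$$
e(\mathbf n)=(m^2+\mathbf n^2)\big(u_{\max_c|n_c|}+O(1)\big),\qquad e_n-e_k=(n^2-k^2)(u_n+O(1))\quad(|k|<|n|).\tag{2.5}
$$

Let $\Lambda=1+|\log(\langle\mathbf p\rangle/n)|$. By (2.5) and (2.1), each factor in $\Phi_n$ equals its value on the constant sequence $u_n$, multiplied by $1+O(\Lambda^2/\lambda(n^2))$. For the three factors outside the sum, $\Lambda$ can be replaced by $1$. A dyadic decomposition gives
$$
\sum_{\mathbf p\in\mathbb Z^4}\frac{\Lambda^6\,(1+\langle\mathbf p\rangle/n)}{\langle\mathbf p\rangle^2(\mathbf p^2+n^2)^2}\le\frac C{n^2}.\tag{2.6}
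$$
Hence $|\Phi_n-\kappa_n|\le C/(n\lambda(n^2))$.

The holomorphic map $b\mapsto(n(\Phi_n-\kappa_n))_n$ therefore sends the ball of radius $\delta$ into the ball of radius $C|g|$. By Cauchy's estimate it is a contraction of the closed ball of radius $\delta/2$. Its fixed point is holomorphic in $g$ and real for $g>0$. This proves the first part of (2.3), and summation gives the second. Since $1+\log x\le x$, we obtain $u_n=\ell(n^2)(1+O(g))$. Then (2.4) follows from (2.5).

For the last claim, let $\eta/N$ be the largest difference between the increments of $u$ and $u'$ up to $N$. Then $|u_n-u_n'|\le\eta n/N$. Replacing $u$ by $u'$ multiplies each factor in $\Phi_n$ by a bounded number of the form $1+O(g\eta(n+\langle\mathbf p\rangle)/N)$. By (2.6), this changes $\Phi_n$ by at most $Cg\eta/N$. The terms with $\mathbf p\notin I^4$ contribute at most $Cn/N^2$. Thus $\eta\le Cg\eta+C$, and so $\eta\le C$. ∎

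**Remark.** The effective wave function at momentum $n$ is $gu_n$, so the effective coupling is $-\Gamma_4(n,0)/(gu_n)^2=1/u_n$. Fix an integer $M>1$ and put $g_j=1/u_{M^j}$. For $M^{j+1}\le N$, (2.3) gives
$$
g_{j+1}-g_j=\beta_jg_j^2+O(g_j^3),\qquad\beta_j=-2\pi^2\log M+O(M^{-j}+M^{2j}N^{-2}).
$$
This is the flow equation of [RV21, §4.5], with the scale set by an external momentum. Here both the domain and the remainder are uniform in the cutoff.

### 2.2. The four-point function

For $t\ge1$, put $G_t(\mathbf n)=G(\mathbf n)\mathbf 1_{\langle\mathbf n\rangle^2\ge t}$ and $Q_{nk}(t)=\epsilon+\sum_{\mathbf p}G_t(n,\mathbf p)G_t(k,\mathbf p)$. Thus $Q_{nk}(1)=Q_{nk}$.

**Lemma 2.2.** *Let $t'=\max(t,n^2,k^2)$. On $\mathcal D_N$,*
$$Q_{nk}(t)=\frac{1+O(g)}{\ell(t')},\qquad\frac1\epsilon=u_N+O(1).$$

*Proof.* We may assume $|n|\ge|k|$. We may also assume $t\le6N^2$, since $G_{6N^2}=0$. Let $j=\min(N,\lfloor\sqrt{t'}\rfloor)$. We compare $Q_{nk}(t)$ with $Q_{j0}=1/u_j$.

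Both $|G_t(n,\mathbf p)|$ and $|G(j,\mathbf p)|$ are at most $C/(t'\lambda(t'))$. By (2.1), the terms with $\mathbf p^2\le t'$ contribute $O(\lambda(t')^{-2})$ to either sum.

For $\mathbf p^2>t'$ we use that $e_n,e_k,e_j,e_0$ are $O(t'\lambda(t'))$. The two summands then differ by at most $Ct'|\mathbf p|^{-6}\lambda(t')^{-2}$.

Hence $Q_{nk}(t)=1/u_j+O(\lambda(t')^{-2})$, which gives the first claim. The second is the case $t=6N^2$. ∎

Together with (2.3), this proves part 1 of Theorem 1.1.

At fixed $N$, the domain $\mathcal D_N$ contains a punctured disk, on which $g_b/g$, $Z_b$ and $m_b^2$ tend to $1$, $1$ and $m^2$ as $g\to0$. The bare parameters are therefore holomorphic at $0$. The renormalization conditions determine their Taylor coefficients, which are the perturbative counterterms. In particular the solution does not depend on $\theta$, and the asymptotic expansion of $S_N$ at $0^+$ is the renormalized perturbation series.

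## 3. Reduction to eigenvalues

### 3.1. Intermediate fields

Let $g>0$, $\phi=\sqrt g\,T$ and $X=\operatorname{diag}(n^2)_{n\in I}$. Up to a constant, the action is $\frac1{2\epsilon}\sum_c\operatorname{Tr}(M_c(\phi)+X+\mu)^2$.

Let $Y_c=Y^0+i\sigma_c$, where $\sigma_c$ is Hermitian and $Y^0$ is any fixed positive definite matrix. Let $\mathbf Y=\sum_cY_c$, with $Y_c$ acting on the $c$-th tensor factor. We linearize each square by a Gaussian integral over $\sigma_c$ and then integrate out $\phi$. This gives the weight
$$
\Xi(Y)=\frac1{\det\mathbf Y}\prod_c\exp\operatorname{Tr}\Big(\frac\epsilon2Y_c^2-(X+\mu)Y_c\Big).
$$
Expectations under $\nu_N$ are normalized $\Xi$-averages of Gaussian expectations with covariance $\mathbf Y^{-1}$. The integrals converge absolutely and do not depend on $Y^0$.

For diagonal matrices $Y_c=\operatorname{diag}(y_{c,n})$ we write $\Xi(y)$, and we set
$$
\Delta(y)=\prod_c\ \prod_{n>0}(y_{c,n}-y_{c,-n})^2\prod_{|n|>|k|}(y_{c,n}-y_{c,k}).
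$$

### 3.2. Angular integration

We use the following theorem of Eynard and Prats Ferrer [EP06, §§4–5]. Fix $\xi,\zeta\in\mathbb C^q$. For permutations $\pi,\pi'$ of $\{1,\dots,q\}$, put
$$
F_\pi(X,Y)=\prod_{\gamma\text{ cycle of }\pi}\Big(\delta_{|\gamma|,1}+\operatorname{Tr}\prod_{j\in\gamma}\frac1{\zeta_j-Y}\,\frac1{\xi_j-X}\Big),
$$
$$
\mathcal M(x,y)_{\pi,\pi'}=\prod_{j=1}^q\Big(\delta_{\pi(j),\pi'(j)}+\frac1{(\xi_j-x)(\zeta_{\pi(j)}-y)}\Big),
$$
where the factors in each trace follow the cyclic order. *The $q!\times q!$ matrices $\mathcal M(x,y)$ commute with one another. If $x$ and $y$ are diagonal matrices with simple spectra, and $\operatorname{Van}$ is the Vandermonde determinant, then*
$$
\int dU\,e^{-\operatorname{Tr}xUyU^*}F_\pi(x,UyU^*)=\frac{\mathrm{const}}{\operatorname{Van}(x)\operatorname{Van}(y)}\sum_\rho\operatorname{sgn}(\rho)\Big[\prod_ne^{-x_ny_{\rho(n)}}\mathcal M(x_n,y_{\rho(n)})\Big]_{\pi,\mathrm{id}} .\tag{3.1}
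$$
Here $dU$ is the Haar measure of the unitary group, $\rho$ runs over permutations, and the constant depends only on the size of the matrices. Both sides are rational in $\xi$ and $\zeta$. For $q=0$ this is the Harish-Chandra–Itzykson–Zuber formula.

**Proposition 3.1.** *For each choice of indices in (1.1), there are rational functions $\mathcal O_N(y)$, independent of $g$ and regular where no $y(\mathbf n)$ vanishes, such that*
$$
S_N(g)=g^{-q}\,\frac{\int\Xi(y)\Delta(y)\,\mathcal O_N(y)\,dy}{\int\Xi(y)\Delta(y)\,dy},\qquad y_{c,n}\in2+i\mathbb R .\tag{3.2}
$$
*The denominator equals $\int\Xi(Y)\,d\sigma$ up to a nonzero factor depending only on $N$. If $d=\min_{\mathbf n}|y(\mathbf n)|\ge10$ and $1\le L\le N$, then*
$$
|\mathcal O_N(y)|\le Cd^{-q},\qquad|\mathcal O_N(y)-\mathcal O_L(y)|\le Cd^{-q}/L.\tag{3.3}
$$

*Proof.* Take $Y^0=2$. By Wick's theorem, $g^qS_N$ is the average of a sum of products of $q$ entries of $\mathbf Y^{-1}$. We write the $j$-th factor as
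$$
\mathbf Y^{-1}=\oint\prod_c\frac{d\zeta_{c,j}}{2\pi i}\ \frac1{\sum_c\zeta_{c,j}}\ \bigotimes_c\frac1{\zeta_{c,j}-Y_c},
$$
where $\zeta_{c,j}$ runs over the boundary of the union of the unit disks centred at the eigenvalues of $Y_c$.

In each colour, $\Xi$ is invariant under conjugation by the centralizer $U(1)\times U(2)^N$ of $X$. We average the product of the $q$ resolvent entries over this group. By Schur–Weyl duality, the result is a linear combination of the expressions
$$\prod_{\gamma\text{ cycle of }\pi}\operatorname{Tr}\prod_{j\in\gamma}(\zeta_{c,j}-Y_c)^{-1}P_{c,j},$$
where $P_{c,j}$ projects on the eigenspace of $X$ attached to an external index. The coefficients do not depend on $N$. We write $P_{c,j}$ as the integral of $(\xi_{c,j}-X)^{-1}$ over a circle of radius $1/2$. This integration kills the terms $\delta_{|\gamma|,1}$ of $F_\pi$. The observable is thus a fixed linear combination of the integrals
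$$
\oint d\xi\oint d\zeta\ \prod_j\frac1{\sum_c\zeta_{c,j}}\ \prod_cF_{\pi_c}(X,Y_c).\tag{3.4}
$$

Since $X$ is degenerate, we replace it in each colour by a nearby real diagonal matrix $x$ with simple spectrum. The integral over $\sigma$ is smooth in $x$. We diagonalize $\sigma_c$, with Jacobian $\operatorname{Van}(y)^2$, and apply (3.1). All permutations $\rho$ contribute equally. We then multiply by $\operatorname{Van}(x)$ and apply $\prod_{n>0}(\partial_{x_n}-\partial_{x_{-n}})$ at $x=X$.

On the matrix side, each derivative must hit the vanishing factor $x_n-x_{-n}$. We recover the original integral times a nonzero constant. On the eigenvalue side, put $\mathcal M_\pm=\mathcal M(n^2,y_{\pm n})$ and denote $\partial_x$ by a dot. The pair $\pm n$ gives $-(y_n-y_{-n})e^{-n^2(y_n+y_{-n})}\mathcal N_n$, where
$$
\mathcal N_n=\mathcal M_+\mathcal M_--\frac{\dot{\mathcal M}_+\mathcal M_--\mathcal M_+\dot{\mathcal M}_-}{y_n-y_{-n}}.
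$$
Put also $\mathcal N_0=\mathcal M(0,y_0)$. We obtain (3.2), with $\mathcal O_N$ defined by substituting $[\mathcal N_0\cdots\mathcal N_N]_{\pi_c,\mathrm{id}}$ for $F_{\pi_c}$ in (3.4).

By commutativity, the numerator in $\mathcal N_n$ equals $\dot{\mathcal M}_+(\mathcal M_--\mathcal M_+)-\mathcal M_+(\dot{\mathcal M}_--\dot{\mathcal M}_+)$. It follows that $\mathcal N_n-1$ is a fixed polynomial in the $(\xi_j-n^2)^{-1}$ and the $(\zeta_j-y_{\pm n})^{-1}$. Each of its monomials contains a factor of the first kind. The residue theorem now shows that $\mathcal O_N$ is rational, with poles only where some $y(\mathbf n)$ vanishes.

Finally, expand $\prod_n\mathcal N_n=\sum_{J\subset\{0,\dots,N\}}\prod_{n\in J}(\mathcal N_n-1)$ in each colour. In the term $J$, shrink the $\zeta$-contours to the boundary of the union of the unit disks centred at the $y_{\pm n}$, $n\in J$. This boundary has length at most $4\pi|J|$. On it, $\|\mathcal N_n-1\|\le C\langle n\rangle^{-2}$ for $n\in J$, and $|\sum_c\zeta_{c,j}|\ge d/2$. Since $|J|^q\le q!\,e^{|J|}$, the series
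$$\sum_J(4\pi|J|)^q\prod_{n\in J}C\langle n\rangle^{-2}$$
over finite sets of non-negative integers converges. The sets with $\max J>L$ contribute $O(1/L)$. This proves (3.3). ∎

## 4. Cutoff-independent bounds

### 4.1. The contours

Let $g\in\Sigma(\theta,r_0)$. We introduce a parameter $H\ge1$ such that $\tau=H|g|^{1/2}$ satisfies $\tau^2\le r_0$. Put $s_n=Q_{nn}^{-1/2}=\ell(n^2)^{1/2}(1+O(g))$. For real $h$, define
$$
t_n(h)=\max\Big(\langle n\rangle^2,\frac{|h|}H\Big),\qquad\psi_n(h)=ih+\frac1{10}\big(|h|-H\langle n\rangle^{1/4}\big)_+,
$$
$$
v_n(h)=s_n\,\frac{\ell(t_n(h))^{1/2}}{\ell(n^2)^{1/2}}\,\psi_n(h).
$$
We integrate along $y_{c,n}=e_n+v_{c,n}$, where $v_{c,n}=v_n(h_{c,n})$. The square root of $\ell$ follows the direction of steepest descent at the scale $t_n(h)$ probed by the field. The real part of $\psi_n$ keeps the contour away from the poles.

**Lemma 4.1.** *For all $h$ and $\mathbf n$, $|y(\mathbf n)|\ge|e(\mathbf n)|/C$.*

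*Proof.* Let $\omega(t)=\exp(\frac i2\arg\ell(t))$. Then $\operatorname{Re}\omega\ge\delta$, and
$$|\omega(t)-\omega(t')|\le C\log(t/t')/\lambda(t')\qquad(t\ge t').\tag{4.1}$$
If $|h_{c,n_c}|<2H\langle n_c\rangle^2$, then $|v_{c,n_c}|\le C\tau|e(\mathbf n)|$. Such terms can be discarded, since $\tau$ is small. We claim that each remaining term $x$ of $y(\mathbf n)=e(\mathbf n)+\sum_cv_{c,n_c}$ satisfies
$$\operatorname{Re}\big(x\,\overline{\omega(|x|)}\big)\ge|x|/C.\tag{4.2}$$

For $x=e(\mathbf n)$, put $t=\langle\mathbf n\rangle^2$. Then $x/|x|=\omega(t)^2+O(g)$ and $|x|/t\asymp\lambda(t)$.

For $x=v_n(h)$ with $|h|\ge2H\langle n\rangle^2$, put $t=|h|/H$. Then $x/|x|=\omega(t)\psi_n/|\psi_n|+O(g)$, with $\operatorname{Re}\psi_n\ge|\psi_n|/21$. Also $|x|/t\asymp H\lambda(t)^{1/2}\le\lambda(t)$.

In both cases (4.1) gives $\omega(|x|)=\omega(t)+O(|g|^{1/2})$, and (4.2) follows.

Let $\rho$ be the largest modulus of these terms. Replacing $\omega(|x|)$ by $\omega(\rho)$ in (4.2) costs at most $C|g||x|\log(\rho/|x|)\le C|g|\rho$. Adding the resulting inequalities shows that the sum of the terms has modulus at least $\rho/C$. ∎

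By (3.3), we thus have $|g^{-q}\mathcal O_N|\le C$ on the contours.

Let $\mathbb P$ be the probability measure with density proportional to $e^{-\frac12\sum h_{c,n}^2}\prod_{c,\,n>0}(h_{c,n}-h_{c,-n})^2$. Put
$$z(\mathbf n)=G(\mathbf n)v(\mathbf n),\qquad w_{c,nk}=\frac{v_{c,n}-v_{c,k}}{e_n-e_k},$$
and define
$$
W_N=\mathcal J\,\prod_{c,n}e^{\frac12(h_{c,n}^2+\epsilon v_{c,n}^2)}\ \prod_{\mathbf n}\frac{e^{z(\mathbf n)}}{1+z(\mathbf n)}\ \prod_{c,\,|n|>|k|}(1+w_{c,nk}),
$$
$$
\mathcal J=\prod_{c,n}\frac{v_n'(h_{c,n})}{is_n}\prod_{c,\,n>0}\Big(\frac{v_{c,n}-v_{c,-n}}{is_n(h_{c,n}-h_{c,-n})}\Big)^2 .
$$

For $g>0$, the contours lie in $\operatorname{Re}y\ge2$ and satisfy $|\operatorname{Re}v|\le|\operatorname{Im}v|/10$. Since $\epsilon>0$, Cauchy's theorem allows us to use them in (3.2). By (1.2), the part of the exponent of $\Xi$ which is linear in $v$ equals $\sum_{\mathbf n}z(\mathbf n)$. Therefore
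$$
S_N(g)=\frac{\mathbb E[W_N\,g^{-q}\mathcal O_N]}{\mathbb E[W_N]}\qquad(g>0).\tag{4.3}
$$
For fixed $h$ and $H$, both integrands are holomorphic in $g$ on the sector.

### 4.2. Large fields

Call $h_{c,n}$ *small* if $|h_{c,n}|\le H\langle n\rangle^{1/4}$, and *large* otherwise. For $n\ge0$, the *block* $i=(c,n)$ consists of $h_{c,n}$ and $h_{c,-n}$. It is large if one of them is. Let $R_i$ be the maximum of their moduli. Under $\mathbb P$ the blocks are independent and symmetric, and $\mathbb Ee^{R_i^2/3}\le C$.

**Theorem 4.2.** *Uniformly in $N$, $g$ and $H$, we have $\mathbb E|W_N|^2\le C$.*

*Proof.* We first bound $W_N$ pointwise.

*The determinant.* Fix $\mathbf n$. Put $\chi_c=|h_{c,n_c}|/\langle\mathbf n\rangle^2$, $z_c=G(\mathbf n)v_{c,n_c}$ and $\hat z_c=z_c\mathbf 1_{\chi_c\le H}$. Note that $\hat z_c=G_t(\mathbf n)v_{c,n_c}$ with $t=t_{n_c}(h_{c,n_c})$. By (2.4),
$$|\hat z_c|\le C\min(\chi_c,H)\,\lambda(\mathbf n^2)^{-1/2}\le C\tau.\tag{4.4}$$
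We claim that
$$
\log\Big|\frac{e^{z(\mathbf n)}}{1+z(\mathbf n)}\Big|\le\frac12\operatorname{Re}\Big(\sum_c\hat z_c\Big)^2+C\sum_c\Big(|\hat z_c|^3+|g|^{1/2}\chi_c^{3/2}\mathbf 1_{\chi_c>H}\Big).\tag{4.5}
$$
If $\chi=\max_c\chi_c\le H$, this is Taylor's formula. If $\chi>H$, then (2.1) gives $|z_c|\le C|g|^{1/2}\chi^{3/2}$ for all $c$. The left-hand side is at most $C|z(\mathbf n)|$ by Lemma 4.1, and the quadratic term is $O(\sum_c|z_c|)$ by (4.4). This proves (4.5).

Fix now $(c,n)$, and write $h=h_{c,n}$ and $t=t_n(h)$. We sum (4.5) over the four other indices.

- The cubic errors sum to at most $C|g|^{3/2}|h|^3/t$. This is $O(\tau^3\langle n\rangle^{-5/4})$ if $h$ is small, and $O(\tau h^2)$ in any case.
- The last errors vanish if $h$ is small. They sum to at most $C|g|^{1/2}|h|^{3/2}\sum_{\mathbf p^2\le|h|}\langle\mathbf p\rangle^{-3}\le C\tau h^2$.
- The terms $\hat z_c^2$ combine with the exponential prefactor of $W_N$ into $\frac12\operatorname{Re}(h^2+Q_{nn}(t)v_n(h)^2)$. This vanishes if $h$ is small. By Lemma 2.2, it always equals $\frac12\operatorname{Re}(h^2+\psi_n^2)+O(gh^2)$, which is at most $h^2/200+C\tau h^2$.

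There remain the products $\hat z_c\hat z_{c'}$ with $c\ne c'$. For blocks $i=(c,n)$ and $j=(c',k)$, their real parts sum to a function $\mathcal B_{ij}$ of these two blocks. Summing (4.4) over the three remaining indices gives
$$
|\mathcal B_{ij}|\le\mathsf a_{ij}R_iR_j,\qquad\mathsf a_{ij}=\frac{C\,\mathbf 1_{c\ne c'}}{(\langle n\rangle+\langle k\rangle)\,\lambda(n^2+k^2)}.
$$
The logarithmic growth of $\lambda$ yields the essential estimate
$$
\sum_{i,j}\mathsf a_{ij}^2\le C\sum_{n=1}^N\frac1{n\lambda(n^2)^2}\le C|g|.\tag{4.6}
$$

*The Vandermonde factors.* Split $w_{c,nk}=w+w'$, where $w$ collects the small variables and $w'$ the large ones. We have
$$|1+w+w'|\le\exp\big(\operatorname{Re}w+\tfrac12|w|^2+2|w'|\big),$$
because $|1+w|\le\exp(\operatorname{Re}w+\frac12|w|^2)$ and this exponential exceeds $1/2$. By (2.4), $|w|\le C\tau|n|^{1/4}/(n^2-k^2)$, so $\sum|w|^2\le C\tau^2$. Each large variable $h$ contributes at most $C|g|^{1/2}|h|^{3/2}\le C\tau h^2$ to $\sum|w'|$. The terms $\operatorname{Re}w$ sum to $\sum_i\mathcal B_i$, where $\mathcal B_i$ depends on the block $i$ only and
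$$|\mathcal B_i|\le\mathsf b_iR_i,\qquad\mathsf b_i=C|g|^{1/2}\langle n\rangle^{-1}\log(2\langle n\rangle).$$

*The Jacobian.* Small blocks contribute $1$ to $\mathcal J$. Since $|v_n'(h)/s_n|\le C(1+|h|)^{1/2}$, a large block contributes at most $C(1+R_i)^2$.

Altogether, for $\tau$ small,
$$
|W_N|\le C\,e^{\mathcal B}\prod_{i\text{ large}}Ce^{R_i^2/50},\qquad\mathcal B=\sum_i\mathcal B_i+\sum_{i<j}\mathcal B_{ij}.
$$
By independence, the fourth power of the product has expectation at most $\prod_i(1+Ce^{-\langle n\rangle^{1/2}/4})\le C$. By the Cauchy–Schwarz inequality, it remains to bound $\mathbb Ee^{4\mathcal B}$.

*The exponential moment.* Expand the exponential. The expansion converges absolutely at fixed $N$, by (4.6). As long as the block $i$ is small, $\mathcal B_i$ and $\mathcal B_{ij}$ are odd functions of it. So if $i$ occurs an odd number of times in a monomial, only the event that $i$ is large contributes.

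Let $\gamma_i$ be independent standard Gaussian variables, and put $\tilde R_i=C_1(\gamma_i+\langle n\rangle^{-1})$. For a suitable numerical constant $C_1$,
$$
\mathbb ER_i^d\le C_1^d(d-1)!!\le\mathbb E\tilde R_i^d\qquad(d\text{ even}),
$$
$$
\mathbb E[R_i^d\mathbf 1_{i\text{ large}}]\le\langle n\rangle^{-1}\mathbb ER_i^{d+4}\le\langle n\rangle^{-1}C_1^d\,d!!\le\mathbb E\tilde R_i^d\qquad(d\text{ odd}).
$$
Comparing monomial by monomial, we get
$$
\mathbb Ee^{4\mathcal B}\le\mathbb E\exp\Big(4\sum_i\mathsf b_i\tilde R_i+4\sum_{i<j}\mathsf a_{ij}\tilde R_i\tilde R_j\Big).
$$
The right-hand side is a Gaussian integral. Its quadratic form has trace zero and Hilbert–Schmidt norm $O(|g|^{1/2})$. The vectors $(\mathsf b_i)$ and $(\mathbb E\tilde R_i)$ are bounded in $\ell^2$. The integral is therefore bounded independently of the dimension. ∎

### 4.3. Small fields

Let $\mathcal E$ be the event that all variables are small. Then $\mathbb P(\mathcal E^c)\le Ce^{-H^2/3}$. On $\mathcal E$ we have $v_{c,n}=is_nh_{c,n}$ and
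$$
W_N=\exp\Big(iB\cdot h-\tfrac12h\cdot Ah+\mathcal R\Big),\tag{4.7}
$$
where
$$
B_{c,n}=\sum_{|k|\ne|n|}\frac{s_n}{e_n-e_k},\qquad A_{(c,n),(c',k)}=\mathbf 1_{c\ne c'}\,s_ns_k\sum_{\mathbf p\in I^3}G(n,k,\mathbf p)^2,
$$
$$
\mathcal R=\sum_{\mathbf n}\Big(z-\frac{z^2}2-\log(1+z)\Big)+\sum_{c,\,|n|>|k|}\big(\log(1+w)-w\big).
$$
The estimates above give $\|A\|_{HS}+\|B\|_2\le C|g|^{1/2}$, and $\operatorname{Tr}A=0$. On $\mathcal E$ they also give
$$
|z(\mathbf n)|\le C\tau\langle\mathbf n\rangle^{-7/4},\qquad|w_{c,nk}|\le C\tau\frac{|n|^{1/4}}{n^2-k^2}.\tag{4.8}
$$
Hence $|\mathcal R|\le C\tau^2$.

The first two terms in (4.7) involve only the part of $h$ which is even in $n$. Under $\mathbb P$ this part is a standard Gaussian vector, independent of the odd part. It follows that $\mathbb E[\mathbf 1_{\mathcal E}|W_N-1|]\le C\tau$. With Theorem 4.2, we obtain
$$
\big|\mathbb E[\mathbf 1_{\mathcal E}W_N]-1\big|+\big|\mathbb E[W_N]-1\big|\le C\big(\tau+e^{-H^2/6}\big).\tag{4.9}
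$$

Choose $r_0$ small and $H_0$ large so that the right-hand side is at most $1/2$ for $H\ge H_0$. Put $r_1=r_0/H_0^2$. With $H=H_0$, both expectations in (4.3) are bounded on $\Sigma(\theta,r_1)$. They are holomorphic there by the theorems of Fubini and Morera. We have proved:

**Corollary 4.3.** *$S_N$ extends holomorphically to $\Sigma(\theta,r_1)$, and $|S_N|\le C$ there for all $N$.*

## 5. Ultraviolet limit and Borel summability

For $0<r\le r_1$, take $H=(r_0/r)^{1/2}$ and define
$$
f_{N,r}(g)=\frac{\mathbb E[\mathbf 1_{\mathcal E}W_N\,g^{-q}\mathcal O_N]}{\mathbb E[\mathbf 1_{\mathcal E}W_N]}.
$$
By Theorem 4.2 and (4.9),
$$|S_N(g)-f_{N,r}(g)|\le Ce^{-r_0/(6r)}\qquad(0<g<r).\tag{5.1}$$

**Lemma 5.1.** *If $6\pi^2r\log N\le1$, then $f_{N,r}$ is holomorphic and bounded by $C$ in the whole disk $|g|<r$.*

*Proof.* The punctured disk lies in $\mathcal D_N$. There $s_n=g^{-1/2}(Q_{nn}/g)^{-1/2}$, and the second factor is single-valued. The small field estimates use only the bounds of Section 2, so they remain valid. On $\mathcal E$, the conclusion of Lemma 4.1 follows from (4.8). A change of sign of $g^{1/2}$ is undone by $h\mapsto-h$. Thus $f_{N,r}$ is single-valued and bounded, and the singularity at $0$ is removable. ∎

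### 5.1. Dependence on the cutoff

**Lemma 5.2.** *There is $\alpha>0$ such that $|f_{N,r}(g)-f_{N',r}(g)|\le CN^{-\alpha}$ for $N'\ge N$ and $0<g<r$.*

*Proof.* Primes refer to the cutoff $N'$. For $g>0$, both $A$ and $B$ are real. Let $\mathbb P_N$ be the probability measure proportional to $e^{-h\cdot Ah/2}\,\mathbb P$. Its normalization is close to $1$ and cancels in $f_{N,r}$. Its density is bounded in $L^2(\mathbb P)$. It therefore suffices to compare $\mathbb E_N\Theta_N$ with $\mathbb E_{N'}\Theta_{N'}$, where
$$\Theta_N=\mathbf 1_{\mathcal E}\,e^{iB\cdot h+\mathcal R}\,g^{-q}\mathcal O_N,\qquad|\Theta_N|\le C.$$
The denominator is the case $q=0$.

*Truncation.* For $2L^2\le N$, define $\Theta_{N,L}$ by four changes. We impose smallness only for $|n|\le L$. In $\mathcal R$ we keep the terms whose indices are all at most $L$ in modulus. In $B\cdot h$ we keep the terms with $|n|\le L$ and $|k|\le2L^2$. We replace $\mathcal O_N$ by $\mathcal O_L$.

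The dropped smallness conditions fail with probability $O(1/L)$. The dropped part of $\mathcal R$ is $O(L^{-1/4})$ by (4.8). The dropped part of $B$ has $\ell^2$ norm $O(L^{-1/4})$. With (3.3), we get
$$\mathbb E_N|\Theta_N-\Theta_{N,L}|\le CL^{-1/4},$$
and likewise for $N'$.

*Change of the coefficients.* By Proposition 2.1, $G'(\mathbf n)/G(\mathbf n)=1+O(\langle\mathbf n\rangle/N)$ on $I^5$. Also $s_n'/s_n=1+O(\langle n\rangle/N)$, by (2.6) and the identity
$$Q_{nn}=\frac1{u_n}-(e_n-e_0)\sum_{\mathbf p}G(n,\mathbf p)^2G(0,\mathbf p).$$
The exponent in $\Theta_{N,L}$ has polynomially many terms in $L$, and each changes by at most $CL^C/N$. The function $g^{-q}\mathcal O_L$ is holomorphic and bounded on a polydisk of radius $1/(Cg)$ around $y$, and $y$ moves by at most $CL^4/(gN)$. By Cauchy's estimate,
$$|\Theta_{N,L}-\Theta_{N',L}|\le CL^C/N.$$

*Change of the measure.* Under $\mathbb P_N$ the even part of $h$ is Gaussian with covariance $(1+A)^{-1}$. It is independent of the odd part, whose law is unchanged. Extend $A$ by zero. Using $\min(1,x)\le x^{1/4}$ in the sum which defines $A$, we find
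$$
|A_{(c,n),(c',k)}|\le\frac{Cg}{\langle n\rangle+\langle k\rangle},\qquad|(A-A')_{(c,n),(c',k)}|\le\frac{CN^{-1/4}}{(\langle n\rangle+\langle k\rangle)^{3/4}}.
$$
Let $D=\operatorname{diag}(\langle n\rangle^{1/4})$. Schur's test with the weight $\langle n\rangle^{-1/2}$ gives $\|D^{\pm1}AD^{\mp1}\|\le Cg$, and likewise for $A'$. Moreover $\|D^{-1}(A-A')D^{-1}\|_{HS}\le CN^{-1/4}$. The resolvent identity yields
$$\big\|D^{-1}\big[(1+A)^{-1}-(1+A')^{-1}\big]D^{-1}\big\|_{HS}\le CN^{-1/4}.$$
The two covariances of the variables with $|n|\le L$ thus differ by at most $CL^{1/2}N^{-1/4}$ in Hilbert–Schmidt norm. Both lie between $1/2$ and $2$. By Pinsker's inequality, the same bound holds for the total variation distance between the two laws.

The total error is $O(L^{-1/4}+L^C/N+L^{1/2}N^{-1/4})$. We conclude by taking for $L$ a small power of $N$. ∎

### 5.2. Factorial bounds

The next lemma is a form of the principle, familiar from the Ramis–Sibuya theorem, that exponentially small errors produce Gevrey asymptotics.

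**Lemma 5.3.** *Let $S$ be holomorphic and bounded by $C_0$ on $\Sigma(\theta,r_1)$. Suppose that for each $r\le r_1$ there is a function $F_r$, holomorphic and bounded by $C_0$ in $|g|<r$, such that $|S-F_r|\le C_0e^{-1/(C_0r)}$ on $(0,r)$. Then for every $\theta'<\theta$, the bound (1.4) holds on $\Sigma(\theta',r_1/4)$. The coefficients depend only on the $F_r$, and the constant only on $C_0,r_1,\theta,\theta'$.*

*Proof.* Put $\rho_j=2^{-j}r_1$, $d_0=F_{\rho_0}$ and $d_j=F_{\rho_j}-F_{\rho_{j-1}}$. We apply the two-constants theorem in the disk and in the sector of radius $\rho_j$, both slit along $(0,\rho_j)$. Harmonic measure is scale invariant, so with $\varepsilon_j=Ce^{-1/(C\rho_j)}$ we get
$$
|d_j|\le\varepsilon_j\quad\text{for }|g|\le\rho_j/2,\qquad|S-F_{\rho_j}|\le\varepsilon_j\quad\text{for }\rho_j/8\le|g|\le\rho_j/4,\ |\arg g|\le\theta'.
$$
The Taylor coefficients of $d_j$ obey $|d_{j,k}|\le\varepsilon_j(2/\rho_j)^k$. Put $a_k=\sum_jd_{j,k}$. Given $g$, choose $l$ with $\rho_l/8<|g|\le\rho_l/4$. Then
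$$
S-\sum_{k<n}a_kg^k=(S-F_{\rho_l})+\sum_{j\le l}\sum_{k\ge n}d_{j,k}g^k-\sum_{j>l}\sum_{k<n}d_{j,k}g^k .
$$
Summing the geometric series in $k$ bounds the right-hand side by $3\sum_j\varepsilon_j(8|g|/\rho_j)^n\le C^{n+1}n!\,|g|^n$. ∎

*Proof of parts 2 and 3 of Theorem 1.1.* Let $N_r=\lfloor e^{1/(6\pi^2r)}\rfloor$. By Corollary 4.3, (5.1) and Lemmas 5.1 and 5.2, the function $S_N$ satisfies the hypotheses of Lemma 5.3 with $F_r=f_{\min(N,N_r),r}$, uniformly in $N$. So (1.4) holds for $S_N$, with coefficients $a_{k,N}$. By uniqueness of asymptotic expansions, these are the renormalized perturbative coefficients.

By Montel's theorem, $(S_N)$ is a normal family on $\Sigma(\theta,r_1)$. Every limit point satisfies the hypotheses of Lemma 5.3 with the same functions $F_r=f_{N_r,r}$. All limit points therefore satisfy (1.4) with the same coefficients $a_k$. By dominated convergence in the sum over $j$, $a_{k,N}\to a_k$.

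Watson's theorem (see [Sok80]) states that a holomorphic function satisfying (1.4) on a sector of opening larger than $\pi$ is the Borel sum of $\sum a_kg^k$. Taking $\theta'>\pi/2$, we see that the limit point is unique. Hence $S_N$ converges locally uniformly. The case $n=1$ of (1.4) makes the convergence uniform on $\Sigma(\theta',r_1/4)$. Since $\theta'<\theta$ can be taken arbitrarily close to $\pi$, the proof is complete. ∎

## 6. The limit measure

The constants above may grow quickly with $q$. To show that the moments determine a measure, we return to the matrix integral. Let $g>0$ be small.

Take $Y^0=\operatorname{diag}(e_n)$. Put $\boldsymbol\sigma=\sum_c\sigma_c$, $\|\sigma\|^2=\sum_c\operatorname{Tr}\sigma_c^2$ and $K=G^{1/2}\boldsymbol\sigma G^{1/2}$. The operator $K$ is Hermitian, and by (1.2),
$$
\frac{\Xi(Y)}{\Xi(e)}=e^{-\frac\epsilon2\|\sigma\|^2}\frac{e^{i\operatorname{Tr}K}}{\det(1+iK)},\qquad\mathbf Y^{-1}=G^{1/2}(1+iK)^{-1}G^{1/2}.\tag{6.1}
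$$
Let $\mathcal Z$ be the integral of this weight over $\sigma$, and let $\mathcal Z_0=\int\exp(-\frac12\sum_{c,n,k}Q_{nk}|\sigma_{c,nk}|^2)\,d\sigma$.

By Proposition 3.1 and the change of variables of §4.1, $\mathcal Z$ equals
$$\Big[s_0\prod_{n>0}s_n^4\prod_{|n|>|k|}(e_n-e_k)\Big]^5\,\mathbb E[W_N]$$
up to a factor depending only on $N$. By (1.3), the bracket is proportional to $\prod_{n,k}Q_{nk}^{-1/2}$. So $\mathcal Z/(\mathcal Z_0\,\mathbb E[W_N])$ depends only on $N$. Let $g\to0$ at fixed $N$, with $H=g^{-1/4}$. Then $\mathcal Z/\mathcal Z_0\to1$ by dominated convergence, and $\mathbb E[W_N]\to1$ by (4.9). Hence
$$\mathcal Z=\mathcal Z_0\,\mathbb E[W_N]\ge\mathcal Z_0/2.\tag{6.2}$$

### 6.1. An absolute bound

For $L=1,2,4,\dots$, put $K_L=G_{L^2}^{1/2}\boldsymbol\sigma G_{L^2}^{1/2}$, so that $K_1=K$. Let $\mathcal Q_L=\epsilon\|\sigma\|^2+\operatorname{Tr}K_L^2$, and let $\gamma_L=\mathcal Z_L^{-1}e^{-\mathcal Q_L/2}d\sigma$ be the associated Gaussian probability measure.

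**Lemma 6.1.** *For every measurable $F$,*
$$
\frac1{\mathcal Z}\int|F|\,\frac{e^{-\frac\epsilon2\|\sigma\|^2}}{|\det(1+iK)|}\,d\sigma\le C\sum_Le^{-L^3/C}\,\|F\|_{L^2(\gamma_L)} .
$$

*Proof.* We have
$$
\mathcal Q_L=\sum_{c,n,k}Q_{nk}(L^2)|\sigma_{c,nk}|^2+\sum_{c\ne c'}\sum_{n,k}\sigma_{c,nn}\sigma_{c',kk}\sum_{\mathbf p\in I^3}G_{L^2}(n,k,\mathbf p)^2 .
$$
Relative to the first form, the second has trace zero and Hilbert–Schmidt norm $O(g^{1/2})$, by Lemma 2.2 and (4.6). Hence $\mathcal Z_1\le C\mathcal Z_0$, and
$$C\mathcal Q_L\ge\sum_{c,n,k}|\sigma_{c,nk}|^2/\lambda_{nk},\qquad\lambda_{nk}=\lambda(\max(n^2,k^2,L^2)).\tag{6.3}$$
To bound the $\gamma_L$-expectation of a convex function, we may therefore treat the entries as independent, with variances $C\lambda_{nk}$.

For fixed $\mathbf p\in I^4$, put $\alpha_n=\langle(n,\mathbf p)\rangle^{-2}$. Then $\sum_n\alpha_n\le C\langle\mathbf p\rangle^{-1}$ and $\sum_n\alpha_n^2\le C\langle\mathbf p\rangle^{-3}$. By (2.1) and (2.4),
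$$G(n,\mathbf p)G(k,\mathbf p)\lambda_{nk}\le C\log(2L)\,\alpha_n\alpha_k.\tag{6.4}$$
The logarithm can be dropped if $\langle(n,\mathbf p)\rangle$ and $\langle(k,\mathbf p)\rangle$ are at least $L/2$. Jensen's inequality gives
$$
\log\frac{\mathcal Z_L}{\mathcal Z_1}\le\frac12\int\|K-K_L\|_{HS}^2\,d\gamma_L\le C\log(2L)\sum_{|\mathbf p|<L}\langle\mathbf p\rangle^{-2}\le CL^2\log(2L).\tag{6.5}
$$

Let $L\ge2$, and let $\|\cdot\|_4$ be the Schatten norm. The colour $c$ part of $K_{L/2}$ is a direct sum of matrices $K^{c,\mathbf p}$. By Wick's theorem, the mean of $\|K^{c,\mathbf p}\|_4^4$ is at most $C\sum_n\alpha_n^2(\sum_k\alpha_k)^2\le C\langle\mathbf p\rangle^{-5}$. So the seminorm $\|K_{L/2}\|_4$ has bounded mean under $\gamma_L$.

By (6.3) and (6.4), we also have $\|K^{c,\mathbf p}\|_{HS}^2\le C(L^2+\mathbf p^2)^{-2}\mathcal Q_L$. Squaring and summing over $\mathbf p$ gives $\|K_{L/2}\|_4\le CL^{-1}\mathcal Q_L^{1/2}$. Gaussian concentration then yields
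$$\gamma_L\big(\|K_{L/2}\|_4^4>(L/2)^2\big)\le Ce^{-L^3/C}.\tag{6.6}$$

Let $E_L$ be the set on which $L$ is the first dyadic integer with $\|K_L\|_4^4\le L^2$. These sets form a partition, because $K_L=0$ for large $L$. Compression does not increase singular values. So on $E_L$,
$$\log\det(1+K^2)\ge\log\det(1+K_L^2)\ge\operatorname{Tr}K_L^2-L^2/2 .$$
The integral over $E_L$ is thus at most $\mathcal Z_L\,e^{L^2/4}\,\gamma_L(E_L)^{1/2}\|F\|_{L^2(\gamma_L)}$. We conclude by (6.2), (6.5) and (6.6). ∎

### 6.2. Convergence and non-triviality

*Proof of part 4 of Theorem 1.1.* Since $\|(1+iK)^{-1}\|\le1$, formula (6.1) and Lemma 6.1 give, for every source $J$,
$$
\int e^{2\operatorname{Re}\langle J,T\rangle}\,d\nu_N\le C\exp\sum_{\mathbf n}\frac{|J_{\mathbf n}|^2}{\Gamma_2(\mathbf n)} .
$$
By (2.4), $\Gamma_2(\mathbf n)\ge\langle\mathbf n\rangle^2/C$. Hence $(\nu_N)$ is tight on $H^{-s}$ for $s>3/2$, and all monomials are uniformly integrable. Any limit point has the moments $S(g)$. Its finite-dimensional marginals have Gaussian tails, so these moments determine it. Thus $\nu_N$ converges to a measure $\nu$.

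The interaction contains the monomial $\frac52g_bZ_b^2|T_0|^4$. First order perturbation theory and (1.4) give
$$
\int|T_0|^4\,d\nu-2\Big(\int|T_0|^2\,d\nu\Big)^2=-\frac{10\,g}{m^8}+O(g^2).
$$
The left-hand side vanishes for every phase invariant Gaussian measure. So $\nu$ is not Gaussian for small $g>0$.

Finally, let $\delta_{\mathbf n}$ be the basis vector of index $\mathbf n$. We have $|[(1+iK)^{-1}]_{\mathbf n\mathbf n}-1|\le\|K\delta_{\mathbf n}\|$. By (6.4), $\int\|K\delta_{\mathbf n}\|^2\,d\gamma_L\le C\log(2L)\langle\mathbf n\rangle^{-2}$. Lemma 6.1 then gives, uniformly in $N$,
$$
\Gamma_2(\mathbf n)\int|T_{\mathbf n}|^2\,d\nu_N=1+O(\langle\mathbf n\rangle^{-1}).
$$
Letting $N\to\infty$ and using (2.3) and (2.5) proves (1.5). ∎

**Remark.** By (1.5), the average of $\mathbf n^2|T_{\mathbf n}|^2$ over a large box tends to $0$ in $L^1(\nu)$. For a free field it tends almost surely to a positive constant. So $\nu$ is singular with respect to every free measure, whatever its mass and field strength.

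## References

[AD21] M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).

[ART15] R. C. Avohou, V. Rivasseau, A. Tanasa, *Renormalization and Hopf algebraic structure of the 5-dimensional quartic tensor field theory*, arXiv:1507.03548.

[BR13] J. Ben Geloun, V. Rivasseau, *A renormalizable 4-dimensional tensor field theory*, Commun. Math. Phys. 318 (2013).

[CF23] A. Chandra, L. Ferdinand, *A stochastic analysis approach to tensor field theories*, arXiv:2306.05305.

[DG15] T. Delepouve, R. Gurau, *Phase transition in tensor models*, arXiv:1504.05745.

[DR16] T. Delepouve, V. Rivasseau, *Constructive tensor field theory: the $T^4_3$ model*, Commun. Math. Phys. 345 (2016), arXiv:1412.5091.

[EP06] B. Eynard, A. Prats Ferrer, *2-matrix versus complex matrix model, integrals over the unitary group as triangular integrals*, Commun. Math. Phys. 264 (2006), arXiv:hep-th/0502041.

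[FMRS86] J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor, *A renormalizable field theory: the massive Gross–Neveu model in two dimensions*, Commun. Math. Phys. 103 (1986).

[GK85] K. Gawędzki, A. Kupiainen, *Gross–Neveu model through convergent perturbation expansions*, Commun. Math. Phys. 102 (1985).

[GW14] H. Grosse, R. Wulkenhaar, *Self-dual noncommutative $\phi^4$-theory in four dimensions is a non-perturbatively solvable and non-trivial quantum field theory*, Commun. Math. Phys. 329 (2014).

[Kon92] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Commun. Math. Phys. 147 (1992).

[LOR15] V. Lahoche, D. Oriti, V. Rivasseau, *Renormalization of an Abelian tensor group field theory: solution at leading order*, arXiv:1501.02086.

[NDE15] V. A. Nguyen, S. Dartois, B. Eynard, *An analysis of the intermediate field theory of $T^4$ tensor model*, arXiv:1409.5751.

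[OPVW15] D. Ousmane Samary, C. I. Pérez-Sánchez, F. Vignes-Tourneret, R. Wulkenhaar, *Correlation functions of a just renormalizable tensorial group field theory: the melonic approximation*, Class. Quantum Grav. 32 (2015) 175012.

[Riv15] V. Rivasseau, *Why are tensor field theories asymptotically free?*, EPL 111 (2015), arXiv:1507.04190.

[RV19] V. Rivasseau, F. Vignes-Tourneret, *Constructive tensor field theory: the $T^4_4$ model*, Commun. Math. Phys. 366 (2019), arXiv:1703.06510.

[RV21] V. Rivasseau, F. Vignes-Tourneret, *Can we make sense out of "Tensor Field Theory"?*, SciPost Phys. Core 4 (2021) 029, arXiv:2101.04970.

[Sok80] A. D. Sokal, *An improvement of Watson's theorem on Borel summability*, J. Math. Phys. 21 (1980).
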